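\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\dee}{\mathrm{d}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Stationary measures for generic Euler-type SDEs\\ with one damped mode: a short proof}
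\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bedrossian, Blumenthal, Callis and Liss proved that an SDE on $\R^d$ with a generic Euler-type nonlinearity, at least two forced modes and fewer than $2d/3$ undamped modes has a unique stationary measure, with a smooth positive density and all polynomial moments. We give a short proof of their theorem. Two explicit correctors turn the energy into a Lyapunov function, so that exit time estimates, random invariant manifolds and quantitative hypoelliptic smoothing are not needed. Trajectories that avoid the damping are excluded by an induction on $d$. The proof also gives more: one damped mode is enough, as those authors expected, and the stationary measure has a stretched exponential moment.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

In a turbulent fluid, energy is supplied to some modes and dissipated in others, and a statistically steady state exists only if the nonlinearity carries it from the former to the latter. A finite-dimensional model of this situation is the SDE
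\begin{equation}\label{eq:SDE}
\dee x_t = B(x_t,x_t)\,\dee t - Ax_t\,\dee t + \sum_{j=1}^d \sigma_j e_j\,\dee W^{(j)}_t
\end{equation}
on $\R^d$. Here $B$ is a symmetric bilinear map that conserves energy, $A$ is a symmetric positive semidefinite matrix, $\sigma_j\in\R$, the $e_j$ are the standard basis vectors, and the $W^{(j)}$ are independent Brownian motions. When $A$ has a kernel, the energy balance does not decide whether a stationary probability measure exists.

Bedrossian, Blumenthal, Callis and Liss \cite{BBCL} showed that one does exist for generic $B$ in a natural class, provided that more than a third of the modes are damped. The purpose of this paper is to prove their theorem by a shorter route, which turns out to need only one damped mode. No result of \cite{BBCL} is used. Beyond It\^o calculus and the Krylov--Bogoliubov theorem, we rely on the qualitative form of H\"ormander's theorem and on three textbook facts about complex varieties, each stated where it is needed.

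\subsection{Results for a fixed nonlinearity}

We write $x=(x^1,\dots,x^d)$ and $Q(x)=B(x,x)$. The following class was introduced in \cite{BBCL}.

\begin{definition}[Constraint class]\label{def:class}
$\Bc=\Bc_d$ is the vector space of symmetric bilinear maps $B:\R^d\times\R^d\to\R^d$ such that
\[
x\cdot Q(x)=0,\qquad \nabla\cdot Q(x)=0,\qquad Q(e_j)=0\qquad (x\in\R^d,\ 1\le j\le d).
\]
\end{definition}

\begin{theorem}\label{thm:main}
Let $d\ge4$. The space $\Bc$ has an open, dense subset $\mathring\Bc$ of full Lebesgue measure for which the following holds. Suppose that $B\in\mathring\Bc$, that $\ker A=\Span\{e_1,\dots,e_J\}$ with $J<d$, and that at least two of the $\sigma_j$ are nonzero. Then \eqref{eq:SDE} has exactly one stationary probability measure $\mu$. It has a smooth, strictly positive Lebesgue density, and for some $\kappa>0$,
\begin{equation}\label{eq:moment}
\int_{\R^d}\exp\big(\kappa|x|^{1/2}\big)\,\dee\mu(x)<\infty .
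\end{equation}
In particular, $\int|x|^p\,\dee\mu<\infty$ for every $0\le p<\infty$.
\end{theorem}

For $J<2d/3$, and with polynomial moments in place of \eqref{eq:moment}, this is \cite[Theorem 1.2]{BBCL}. The range $J<d$ was predicted in \cite[Remark 1.3]{BBCL}.

\begin{remark}
The assumption $d\ge4$ is also made in the proof in \cite[Section 3.2]{BBCL}, and it is necessary. We have $\Bc_2=\{0\}$. In $\Bc_3$, consider the open set of fields $Q=(\alpha x^2x^3,\beta x^1x^3,-(\alpha+\beta)x^1x^2)$ with $\alpha,\beta>0$, and take $A=\mathrm{diag}(0,1,1)$ and $\sigma=(1,0,1)$. The drift of $\beta(x^1)^2-\alpha(x^2)^2$ is then $\beta+2\alpha(x^2)^2\ge\beta$, so there is no stationary measure with finite second moments.
\end{remark}

\subsection{Outline of the argument}\label{sec:outline}

Put $F(x)=Q(x)-Ax$ and $D(x)=Ax\cdot x$. The generator $\Lc=F\cdot\nabla+\frac12\sum_j\sigma_j^2\partial_j^2$ of \eqref{eq:SDE} satisfies
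\begin{equation}\label{eq:energy}
\Lc|x|^2=|\sigma|^2-2D(x),\qquad |\sigma|^2=\textstyle\sum_j\sigma_j^2 .
\end{equation}
As usual, it follows that solutions are global and define a Feller semigroup. The kernel of $A$ lies in the hyperplane $\Hc=\{x^d=0\}$, and the coordinate axes in $\Hc$ consist of equilibria of $Q$. We set
\[
\Ec=\bigcup_{i<d}\R e_i,\qquad r(x)=\dist(x,\Ec).
\]
The linearization of $Q$ at $e_i$ is $L_i=2B(e_i,\cdot)$. Its $i$th row and column vanish (see Section~\ref{sec:class}), so $L_i$ and $L_i^\top$ preserve $e_i^\perp$. We work under three conditions on $B$.

\begin{itemize}
\item[(1)] (Instability) Each $L_i$ has an eigenvalue with positive real part and one with negative real part.
\item[(2)] (Kalman rank conditions) For $i\ne j$, each of the families $\{L_i^ke_j\}_{k\ge0}$ and $\{(L_i^\top)^ke_j\}_{k\ge0}$ spans $e_i^\perp$.
\item[(3)] (No hidden trajectories) A solution of $\dot x=Q(x)$ that stays in $\Hc$ during a nontrivial time interval is a point of $\Ec$.
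\end{itemize}

Theorem~\ref{thm:main} is the combination of the next two statements, proved in Sections~\ref{sec:existence} and~\ref{sec:generic} respectively.

\begin{proposition}\label{prop:sufficient}
If $B\in\Bc$ satisfies \textup{(1)--(3)}, then the conclusions of Theorem~\ref{thm:main} hold for all $A$ and $\sigma$ as in that theorem.
\end{proposition}

\begin{proposition}\label{prop:generic}
For $d\ge4$, conditions \textup{(1)--(3)} hold outside the zero set of a nonzero polynomial on $\Bc$.
\end{proposition}

\subsubsection*{Correcting the energy}

By \eqref{eq:energy}, the energy controls $D$. Our first corrector, an average of $(x^d)^2$ along the conservative flow, turns control of $D$ into control of $r^2$. Our second corrector, a regularized modulus of one unstable coordinate near each half-axis, turns control of $r^2$ into control of $|x|^{1/2}$.

Two observations keep this short. First, the error in linearizing $Q$ along an axis is $O(r^2)$, which is exactly what the first corrector pays for. There is therefore no need to locate a stable manifold. Second, by (2), the noise acts \emph{directly} on the unstable coordinate even when only two modes are forced. Hypoellipticity therefore plays no role in existence.

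\subsubsection*{Excluding hidden trajectories}

The complex trajectories contained in $\{x^d=0\}$ form a projective algebraic set. If this set is finite for one $B$, then it is finite for generic $B$. We produce one such $B$ by adding a conserved coordinate to a generic system of dimension $d-1$.

\subsection{Earlier work and discussion}

The closest work is \cite{BBCL}. From it we take the setting, the coordinates on $\Bc$, and the plan of isolating dynamical conditions and then proving them generic. Conditions (1) and (3) are variants of theirs. Their existence proof combines a criterion of Bedrossian and Liss \cite{BL} with exit time estimates near the axes, which rest on quantitative hypoelliptic smoothing, a random center-stable manifold and a cone argument. Their genericity proof requires hyperbolicity of the $L_i$ on $e_i^\perp$, and a transversality argument for $(x,\dot x,\ddot x)$ that is the source of the bound $2d/3$. Their method also yields something that ours does not: a lower bound of order $|x|^2/\log|x|$ on the time-averaged dissipation, where we obtain only $|x|^{1/2}$. A second theorem of \cite{BBCL} allows $J<d$ when $B$ is resampled at random times. We recover it in Section~\ref{sec:switching}.

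Williamson \cite{W} earlier proved existence for elliptic noise and unstable undamped equilibria. As described in \cite[Section 1.4]{BBCL}, he assumes that some time derivative of the damped modes is bounded below by a multiple of the distance to those equilibria. Our inequality \eqref{eq:observe} is an integrated form of that assumption, which we show to be generic in $\Bc$. The paper \cite{BL} treats, among other cases, kernels that contain no nonzero trajectory and kernels made of unstable equilibria whose instability is directly forced. Herzog and Mattingly \cite{HM24} obtain stationary measures for randomly split models with a bounded number of damped modes.

Adding correctors to the energy is an established method; see Hairer and Mattingly \cite{HaM} for oscillator chains, and F\"oldes, Glatt-Holtz and Herzog \cite{FGH} for the Lorenz system with an undamped axis. Integrating the dissipation along the flow, as in our first corrector, is a standard way of making a Lyapunov function strict \cite{MM}. The proof of positivity in Section~\ref{sec:finish} is a special case of the maximum principle of Stroock and Varadhan \cite{SV} combined with the scaling method of Jurdjevic and Kupka \cite{JK}; see also \cite{HM15}.

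\section{Construction of the stationary measure}\label{sec:existence}

In this section we prove Proposition~\ref{prop:sufficient}. The letters $c,C$ denote positive constants that depend only on $B$, $A$ and $\sigma$. Since $A$ is positive semidefinite and $e_d\perp\ker A$,
\begin{equation}\label{eq:D}
(x^d)^2+|Ax|\le C(1+D(x)).
\end{equation}

\subsection{A corrector away from the axes}

Let $\varphi_s$ be the flow of $Q$, which preserves $|x|$. For $\theta\in\Sp^{d-1}$ let $g_\theta(s)=(e_d\cdot\varphi_s(\theta))^2$, and for $x\neq0$ define
\[
\Phi(x)=|x|\int_0^1(1-s)\,g_{x/|x|}(s)\,\dee s .
\]

\begin{lemma}\label{lem:Phi}
For $|x|\ge1$ we have $0\le\Phi\le Cr$, $|\nabla\Phi|\le C$, and
\[
\Lc\Phi\ge c\,r^2-C(1+D).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:observe}
\int_0^1g_\theta(s)\,\dee s\ge c\,r(\theta)^2\qquad(\theta\in\Sp^{d-1}).
\end{equation}
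The left side is continuous, and by (3) it is positive off $\Ec$. By compactness it suffices to treat $\theta$ near $\pm e_i$ with $i<d$. Let $y$ be the projection of $\theta$ onto $e_i^\perp$. Then $r(\theta)=|y|$ and $\theta=\pm e_i+y+O(|y|^2)$, so that
\[
e_d\cdot\varphi_s(\theta)=e_d\cdot e^{\pm sL_i}y+O(|y|^2)\qquad(0\le s\le1).
\]
If $e_d\cdot e^{\pm sL_i}y$ vanishes on $[0,1]$, then $y$ is orthogonal to every $(L_i^\top)^ke_d$, and $y=0$ by (2). So the quadratic form $\int_0^1(e_d\cdot e^{\pm sL_i}y)^2\,\dee s$ is positive definite on $e_i^\perp$, and \eqref{eq:observe} follows.

Now let $\theta=x/|x|$. Since $Q$ is quadratic, $\varphi_t(x)=|x|\varphi_{t|x|}(\theta)$. Differentiating $\Phi(\varphi_t(x))$ at $t=0$ and integrating by parts gives
\[
Q\cdot\nabla\Phi=|x|^2\int_0^1(1-s)g_\theta'(s)\,\dee s=|x|^2\int_0^1g_\theta(s)\,\dee s-(x^d)^2\ge c\,r(x)^2-(x^d)^2 .
\]
The function $\Phi$ is smooth off the origin, positively homogeneous of degree one, and zero on $\Ec$. Hence its first and second derivatives are bounded on $|x|\ge1$, and $\Phi\le Cr$. The remaining terms of $\Lc\Phi$ are thus $O(1+|Ax|)$, and we conclude by \eqref{eq:D}.
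\end{proof}

\subsection{A corrector near the axes}

Let $u=\pm e_i$ with $i<d$, and let $L=2B(u,\cdot)=\pm L_i$. By (1) there are $\lambda\in\C$ with $\re\lambda>0$ and a nonzero linear map $z=z_u:\R^d\to\C$ with $z(Lx)=\lambda z(x)$. Since $Le_i=0$, we have $z(e_i)=0$. On the other hand,
\begin{equation}\label{eq:direct}
z(e_j)\ne0\qquad\text{for all }j\ne i .
\end{equation}
Indeed, if $z(e_j)=0$, then $z$ vanishes on every $L^ke_j$, hence on $e_i^\perp$ by (2), and hence everywhere.

Choose a smooth function $\chi_u:\R^d\setminus\{0\}\to[0,1]$, positively homogeneous of degree zero, that equals $1$ where $x\cdot u\ge0.9|x|$ and is supported in the cone $\Gamma_u=\{x\cdot u\ge0.8|x|\}$. Summing over the $2(d-1)$ choices of $u$, define
\[
\Psi=\sum_u\chi_uf_u,\qquad f_u(x)=\Big(|z_u(x)|^2+\frac1{|x|}\Big)^{1/2}.
\]

\begin{lemma}\label{lem:Psi}
For $|x|$ sufficiently large we have $0\le\Psi\le C(1+r)$, $|\nabla\Psi|\le C$, and
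\[
\Lc\Psi\ge c|x|^{1/2}-C(1+r^2+D).
\]
\end{lemma}

\begin{proof}
Fix $u=\pm e_i$ and drop it from the notation. Since two modes are forced, there is $j\ne i$ with $\sigma_j\ne0$. Write $x\in\Gamma$ as $x=au+y$ with $y\perp u$. Then $a\ge0.8|x|$, $|y|=r$, and
\begin{equation}\label{eq:expand}
Q(x)=aLy+Q(y).
\end{equation}
Put $w=|x|^{-1/2}$. From \eqref{eq:expand}, $z(x)=z(y)$ and $Q\cdot\nabla w=0$ we get
\[
\Lc z=a\lambda z+O(r^2+|Ax|),\qquad\Lc w=O(1).
\]
Now $f=|G|$, where $G=(z,w)$ takes values in $\C\times\R=\R^3$. At $G$, the Euclidean norm has gradient $G/f$ and Hessian $\Pi/f$, where $\Pi$ is the orthogonal projection onto $G^\perp$. The chain rule and \eqref{eq:D} give
\[
\Lc f=\frac{G\cdot\Lc G}{f}+\sum_{k}\frac{\sigma_k^2|\Pi\partial_kG|^2}{2f}
\ \ge\ \frac{a(\re\lambda)|z|^2}{f}+\frac{\sigma_j^2|\Pi\partial_jG|^2}{2f}-C(1+r^2+D).
\]
The two fractions on the right are nonnegative, and one of them is always large.
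\begin{itemize}
\item If $|z|\ge w$, then $|z|^2/f\ge w/\sqrt2$. The first fraction is at least $c|x|w=c|x|^{1/2}$.
\item If $|z|\le w$, then $f\le\sqrt2w$, and $G$ makes an angle of at least $\pi/4$ with the plane $\C\times\{0\}$. Since $\partial_jG=(z(e_j),0)+O(|x|^{-3/2})$, we have $|\Pi\partial_jG|\ge|z(e_j)|/2$ for large $|x|$. By \eqref{eq:direct}, the second fraction is at least $c/w=c|x|^{1/2}$.
\end{itemize}
Thus $\Lc f\ge c|x|^{1/2}-C(1+r^2+D)$ on $\Gamma$ for large $|x|$.

It remains to account for the cutoff. On $\Gamma$ we have $f\le C(1+r)$ and $|\nabla f|\le C$, while $|\nabla\chi|\le C|x|^{-1}$ and $|\nabla^2\chi|\le C|x|^{-2}$. This gives the bounds on $\Psi$ and $\nabla\Psi$. By \eqref{eq:expand}, $|Q(x)|\le C|x|r$, so $|\Lc\chi|\le C(1+r)$ and
\[
\Lc(\chi f)-\chi\Lc f=f\Lc\chi+\sum_k\sigma_k^2\,\partial_k\chi\,\partial_kf=O(1+r^2).
\]
Summing over $u$ yields $\Lc\Psi\ge c|x|^{1/2}\sum_u\chi_u-C(1+r^2+D)$. This is the claim wherever some $\chi_u$ equals $1$. Elsewhere $r^2\ge0.19|x|^2$, and the claim follows after enlarging $C$.
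\end{proof}

\subsection{Completing the proof of Proposition~\ref{prop:sufficient}}\label{sec:finish}

\subsubsection*{Existence and moments}

Take $K$ large, and let $\Theta$ be $K\Phi+\Psi$ multiplied by a smooth nonnegative cutoff that vanishes near the origin and equals $1$ outside a ball. By Lemmas~\ref{lem:Phi} and~\ref{lem:Psi}, on all of $\R^d$ we have
\begin{equation}\label{eq:Theta}
0\le\Theta\le C(1+r),\qquad|\nabla\Theta|\le C,\qquad\Lc\Theta\ge c|x|^{1/2}+r^2-C(1+D).
\end{equation}
For $M$ large, \eqref{eq:energy} and \eqref{eq:Theta} show that $V=M(1+|x|^2)-\Theta$ satisfies
\[
1+|x|^2\le V\le C(1+|x|^2),\qquad|\nabla V|^2\le CV,\qquad\Lc V\le C-cV^{1/4}.
\]
For $U=\exp(\eta V^{1/4})$ with $\eta>0$, the chain rule then gives
\[
\Lc U\le\tfrac\eta4V^{-3/4}U\big(\Lc V+C\eta V^{-3/4}|\nabla V|^2\big)\le\tfrac\eta4V^{-3/4}U\big(C-(c-C\eta)V^{1/4}\big).
\]
Fix $\eta$ small. The right side is at most $-U^{1/2}$ for large $|x|$, so $\Lc U\le C-U^{1/2}$ on $\R^d$. It\^o's formula, localization and $U\ge0$ give
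\[
\frac1T\int_0^T\E\,U^{1/2}(x_t)\,\dee t\le C+\frac{U(x_0)}T .
\]
The time-averaged laws are therefore tight. By the Krylov--Bogoliubov theorem \cite[Chapter 3]{DPZ}, any weak limit point $\mu$ as $T\to\infty$ is stationary. It satisfies $\int U^{1/2}\,\dee\mu\le C$, which implies \eqref{eq:moment}.

\subsubsection*{Smoothness}

Let $\mu$ now be any stationary probability measure, and fix $i\ne j$ with $\sigma_i\sigma_j\ne0$. Since $\nabla\cdot F=-\tr A$, in the sense of distributions we have
\begin{equation}\label{eq:FP}
\tilde\Lc\mu+(\tr A)\mu=0,\qquad\tilde\Lc=-F\cdot\nabla+\tfrac12\textstyle\sum_k\sigma_k^2\partial_k^2 .
\end{equation}
H\"ormander's theorem \cite{H} states that an operator $\sum_{k\ge1}X_k^2+X_0+q$ with smooth real coefficients is hypoelliptic if the Lie algebra generated by the vector fields $X_0,X_1,\dots$ spans $\R^d$ at each point. For a constant field $v$ we have $[v,[e_i,F]]=L_iv$. Our Lie algebra thus contains $e_i$ and all $L_i^ke_j$, and these span $\R^d$ by (2). So $\mu$ has a smooth density $\rho\ge0$.

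\subsubsection*{Positivity}

Suppose that the closed set $N=\{\rho=0\}$ is nonempty. Let $y_t$ be the diffusion with generator $\tilde\Lc$ started at a point of $N$. It is global because $\tilde\Lc|x|^2\le C(1+|x|^2)$. By \eqref{eq:FP}, $\tilde\Lc\rho\le0$. Hence $\rho(y_t)$ is a nonnegative local supermartingale starting at $0$, and $y_t\in N$ almost surely.

The noise is additive, so $y_t$ depends continuously on the Brownian path, and Wiener measure has full support. Therefore $N$ is forward invariant under $\dot y=-F(y)+v$ for every $v\in\Span\{e_i,e_j\}$. Taking $v=0$ shows that $N$ is forward invariant under the flow $\psi_t$ of $-F$. Using $nv$ for a time $1/n$ and letting $n\to\infty$ shows that the linear subspace
\[
T=\{v\in\R^d:\ N+\R v\subset N\}
\]
contains $e_i$ and $e_j$.

Let $x\in N$ and $v\in T$. The curve $y(t)=\psi_{t/n^2}(x+nv)-nv$, $t\geq 0$, lies in $N$, starts at $x$, and solves $\dot y=-n^{-2}F(y+nv)$. This vector field tends to the constant $-Q(v)$ locally uniformly as $n\to\infty$. So $x-tQ(v)\in N$ for all $t\ge0$. Apply this with $ne_i\pm v/n\in T$ in place of $v$. Since $Q(ne_i\pm v/n)\to\pm L_iv$, we find that $L_iv\in T$. By (2), $T=\R^d$. Then $\rho\equiv0$, a contradiction.

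\subsubsection*{Uniqueness}

Let $\rho_1\ne\rho_2$ be stationary densities and $\nu=(\rho_1-\rho_2)^+\,\dee x$. The semigroup $P_t^*$ acting on measures preserves order, so $P_t^*\nu\ge\nu$. It also preserves mass, so $P_t^*\nu=\nu$. After normalization, $\nu$ is a stationary probability measure whose density vanishes on the nonempty open set $\{\rho_1<\rho_2\}$. This contradicts positivity, and Proposition~\ref{prop:sufficient} is proved. \qed

\section{Genericity of the dynamical conditions}\label{sec:generic}

In this section we prove Proposition~\ref{prop:generic}. We work in the complexification $\Bc_d^\C$, and extend the dot product and the notation $\perp$ bilinearly to $\C^d$. A property is called \emph{generic} if it holds outside the zero set of a nonzero polynomial $P$ on $\Bc^\C_d$. Such a $P$ cannot vanish identically on the real space $\Bc_d$, so $\Bc_d\cap\{P\ne0\}$ is open, dense and of full measure.

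\subsection{The constraint class and the linearizations}\label{sec:class}

Let $b^i_{jk}=e_i\cdot B(e_j,e_k)=b^i_{kj}$. Conservation of energy is equivalent to
\begin{equation}\label{eq:triad}
b^i_{jk}+b^j_{ik}+b^k_{ij}=0\qquad\text{for all }i,j,k,
\end{equation}
and $Q(e_j)=0$ means $b^i_{jj}=0$ for all $i$. Together these force $b^j_{ij}=0$, so the divergence condition is automatic. Thus $b^i_{jk}=0$ unless $i,j,k$ are distinct. For each set $\{i,j,k\}$ of three indices, any two of the coefficients in \eqref{eq:triad} can be chosen freely.

Since $(L_i)_{jk}=2b^j_{ik}$, the $i$th row and column of $L_i$ vanish. Moreover, for fixed $i$, the restriction of $L_i$ to $e_i^\perp$ ranges over all $(d-1)\times(d-1)$ matrices with zero diagonal as $B$ varies.

\begin{lemma}\label{lem:linear}
Condition \textup{(2)} is generic for $d\ge2$. For $d\ge4$, the condition that $\tr L_i^3\ne0$ for all $i$ is generic, and for real $B$ it implies \textup{(1)}.
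\end{lemma}

\begin{proof}
Each spanning requirement in (2) is the nonvanishing of a determinant formed from the powers $k\le d-2$. So we have finitely many polynomials in $B$, and need for each one a point where it is nonzero. For $d=2$, condition (2) is trivial. For $d\ge3$, let $L_i$ permute the standard basis of $e_i^\perp$ in a single cycle. For the trace, let $L_i$ permute three of these basis vectors cyclically and annihilate the others.

If a real matrix has only purely imaginary eigenvalues, then the trace of its cube is both real and purely imaginary, and so is zero. Hence $\tr L_i^3\ne0$ gives an eigenvalue off the imaginary axis. Since $\tr L_i=0$, there are eigenvalues on both sides of it.
\end{proof}

\subsection{Invariant lines in $\Hc$}

We use the following standard facts; see \cite[Chapters 2--4]{M}.
\begin{itemize}
\item[(A)] An irreducible projective variety of positive dimension meets every hyperplane and has no isolated points in the Euclidean topology. Hence an algebraic set $Z\subset\CP^n$ is finite if some hyperplane meets it only in isolated points of $Z$, or not at all.
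\item[(B)] The projection to $\C^m$ of a Zariski closed subset of $\C^m\times\CP^n$ is Zariski closed.
\item[(C)] Let $X$ be quasi-projective and let $Y\subset\C^m\times X$ be Zariski closed. If the fiber of $Y$ over each point of $X$ has codimension greater than $\dim X$ in $\C^m$, then $\dim Y<m$, and so the projection of $Y$ lies in a proper algebraic subset of $\C^m$.
\end{itemize}

\begin{lemma}\label{lem:lines}
Let $d\ge3$. For generic $B\in\Bc_d^\C$, every $x\in\C^d$ with $x^d=0$ and $Q(x)\in\C x$ has at most one nonzero coordinate.
\end{lemma}

\begin{proof}
If $x$ has exactly two nonzero coordinates $x^j$ and $x^k$, then $e_d\cdot Q(x)=2b^d_{jk}x^jx^k$. So $Q(x)\notin\C x$ under the generic condition $b^d_{jk}\ne0$.

Suppose that $x$ has at least three nonzero coordinates. Then the linear map $B\mapsto Q(x)$ has image $x^\perp$. To see this, fix $j$ with $x^j\ne0$. For each $i\ne j$, choose $k\notin\{i,j\}$ with $x^k\ne0$. The quadratic fields $y\mapsto y^k(y^je_i-y^ie_j)$ belong to the class, and their values at $x$ are $d-1$ independent vectors.

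The condition $Q(x)\in\C x$ therefore has codimension $d-1$ in $\Bc_d^\C$ if $x\cdot x\ne0$, and codimension $d-2$ if $x\cdot x=0$. The corresponding sets of points $[x]\in\CP^{d-1}$ with $x^d=0$ have dimensions at most $d-2$ and $d-3$. Apply (C) to each.
\end{proof}

\subsection{Trajectories in $\Hc$}

Define homogeneous polynomials $h_0(x)=x^d$ and $h_{k+1}=Q\cdot\nabla h_k$, and let
\[
Z_B=\{[x]\in\CP^{d-1}:\ h_k(x)=0\text{ for all }k\ge0\}.
\]
The $h_k$ are the time derivatives of the last coordinate along $\dot x=Q(x)$. Solutions are analytic, so $[x]\in Z_B$ exactly when the local solution through $x$ stays in $\{x^d=0\}$. In particular, $Z_B$ is invariant under the local flow and contains $[e_1],\dots,[e_{d-1}]$.

For $i<d$, induction on $k$ gives $h_k(e_i+y)=e_d\cdot L_i^ky+O(|y|^2)$. Working in the chart $x^i=1$, we see that $[e_i]$ is an isolated point of $Z_B$ provided that
\begin{equation}\label{eq:isolated}
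y\in e_i^\perp\ \text{ and }\ e_d\cdot L_i^ky=0\ \text{ for all }k\ge0\quad\Longrightarrow\quad y=0 .
\end{equation}
Note that (2) implies \eqref{eq:isolated}.

\begin{proposition}\label{prop:hidden}
For $d\ge2$ and generic $B\in\Bc_d^\C$, we have $Z_B=\{[e_1],\dots,[e_{d-1}]\}$.
\end{proposition}

For real $B$ this implies (3). Together with Lemma~\ref{lem:linear}, it therefore completes the proofs of Proposition~\ref{prop:generic} and Theorem~\ref{thm:main}.

\begin{proof}
We use induction on $d$. The case $d=2$ is trivial, so let $d\ge3$.

\emph{Step 1: it suffices to find one $B_0$ with $Z_{B_0}$ finite.} Given such a $B_0$, choose a hyperplane disjoint from $Z_{B_0}$. By (B), it is disjoint from $Z_B$ for generic $B$, and then $Z_B$ is finite by (A). Each point $[x]$ of a finite invariant set is fixed by the flow, so $Q(x)\in\C x$. Lemma~\ref{lem:lines} now gives the assertion.

\emph{Step 2: construction of $B_0$.} Write $x=(x^1,x')$ with $x'=(x^2,\dots,x^d)\in\C^{d-1}$. Choose $B'\in\Bc^\C_{d-1}$, in the variables $x'$, that satisfies both (2) and the induction hypothesis. Denote its quadratic field by $Q'$ and its linearizations by $L_2',\dots,L_d'$. For a skew-symmetric matrix $S$ on $\C^{d-1}$, to be chosen, set
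\[
Q_0(x)=\big(0,\ Q'(x')+x^1Sx'\big).
\]
This field conserves energy and vanishes on the axes, so it defines $B_0\in\Bc_d^\C$. The hyperplane $\{x^1=0\}$ is invariant and carries the dynamics of $Q'$. Hence
\[
Z_{B_0}\cap\{x^1=0\}=\{[e_2],\dots,[e_{d-1}]\}.
\]
By (A), it remains to choose $S$ so that $B_0$ satisfies \eqref{eq:isolated} for $2\le i\le d-1$.

The space $R_i=\{L_i'y':y'\in\C^{d-1},\ y^i=y^d=0\}$ has dimension at most $d-3$. As $S$ varies, $Se_i$ ranges over a space of dimension $d-2$. So each condition $Se_i\in R_i$ defines a proper subspace of the skew-symmetric matrices, and we can choose $S$ with $Se_i\notin R_i$ for all $2\le i\le d-1$.

Let $y=(y^1,y')$ satisfy the hypothesis of \eqref{eq:isolated} for $B_0$. We have
\[
L_i^{k+1}y=\big(0,(L_i')^kv\big),\qquad\text{where }v=L_i'y'+y^1Se_i\in e_i^\perp .
\]
Property \eqref{eq:isolated} for $B'$ gives $v=0$. Since $y^i=y^d=0$, this implies $y^1Se_i\in R_i$, and so $y^1=0$. Then $L_i^ky=(0,(L_i')^ky')$ for all $k\geq0$, and \eqref{eq:isolated} for $B'$ gives $y'=0$.
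\end{proof}

\section{Nonlinearities that switch in time}\label{sec:switching}

This section is not needed for Theorem~\ref{thm:main}. We show that \eqref{eq:Theta} also gives the second theorem of \cite{BBCL}.

Let $d$, $A$ and $\sigma$ be as in Theorem~\ref{thm:main}. Let $\mathring\Bc$ be the set provided by Proposition~\ref{prop:generic}, and let $m$ be a probability measure on it. One step of the \emph{switched chain} consists of drawing $B$ from $m$, drawing $t$ uniformly from $[1/2,3/2]$, and running \eqref{eq:SDE} for time $t$, all choices being independent. In \cite[Section 1.3]{BBCL}, $m$ is uniform on a ball.

\begin{theorem}
The switched chain has a stationary distribution.
\end{theorem}

\begin{proof}
Fix $B\in\mathring\Bc$ and let $\Delta_B(x_0)=\E\int_0^{1/2}D(x_s)\,\dee s$. Put $\tau=\frac12-s$. For $0\le s\le\frac12$, \eqref{eq:Theta} and Young's inequality give
\[
(\partial_s+\Lc)(\tau^2\Theta)=\tau^2\Lc\Theta-2\tau\Theta\ge c\tau^2|x|^{1/2}-C(1+D).
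\]
The function $\tau^2\Theta$ has bounded gradient, is nonnegative at $s=0$, and vanishes at $s=\frac12$. It\^o's formula therefore yields
\[
\Delta_B(x_0)\ge c\int_0^{1/2}\tau^2\,\E|x_s|^{1/2}\,\dee s-C .
\]
The function $q=(1+|x|^2)^{1/4}$ satisfies $\Lc q\ge-Cq$, so $\E q(x_s)\ge e^{-Cs}q(x_0)$. Hence $\Delta_B(x_0)\ge c|x_0|^{1/2}-C$, with constants depending on $B$. By Fatou's lemma, $\Delta(x)=\int\Delta_B(x)\,m(\dee B)$ tends to infinity as $|x|\to\infty$.

The transition operator $\mathcal P$ of the chain is Feller by dominated convergence, and \eqref{eq:energy} gives $\mathcal P|x|^2\le|x|^2+\frac32|\sigma|^2-2\Delta(x)$. Iterating, we obtain $\frac1n\sum_{k<n}\mathcal P^k\Delta(0)\le\frac34|\sigma|^2$. The averaged laws of the chain started at $0$ are thus tight, and the Krylov--Bogoliubov theorem applies.
\end{proof}

\end{document}
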